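\documentclass[11pt]{amsart}
\usepackage[centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bb}{\mathsf{b}}
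\newcommand{\cc}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tq}{\tilde{q}}
\newcommand{\ty}{\tilde{y}}
\newcommand{\fsl}{\mathfrak{sl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{The quantum modularity of tails of colored Jones polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The colored Jones polynomials of an adequate link converge to a $q$-series called the tail, and Yuasa constructed such tails for $\fsl_3$. Their modular behavior has been known only in special cases, mostly products of theta and false theta functions. In this paper, we prove that every one of these tails is a component of a vector-valued quantum modular form for $\mathrm{SL}_2(\bZ)$, whose cocycle continues meromorphically to a cut plane. The same holds for every convergent $q$-hypergeometric multisum, in particular for Nahm sums of any rank. The proof writes a Nahm sum in $q$ as a discrete Wronskian of a state integral and the same Nahm sum in the modular transform of $q$.
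\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sect:intro}
A link and a simple Lie algebra $\mathfrak{g}$ determine a family of Laurent polynomials in $q$, the colored $\mathfrak{g}$-Jones polynomials, indexed by irreducible representations. For many links the lowest coefficients stop changing as the representation grows, and a power series appears in the limit. In this paper, we study how these power series transform under the modular group.

Dasbach and Lin~\cite{DL06} found this phenomenon for $\fsl_2$ and alternating knots. The limit was shown to exist by Armond~\cite{Arm13} for adequate links and by Garoufalidis and L\^e~\cite{GL15} for alternating links. Yuasa~\cite{Yua20} proved its existence for $\fsl_3$ and anti-parallel $B$-adequate links. Recently, Berry et al.~\cite{BGHPZ26} obtained a similar limit for the colored HOMFLY-PT polynomials of rational knots.

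\begin{dfn}
Color a link $L$ by the one-row Young diagram with $n$ boxes. Let $\hat{J}^{\mathfrak{g}}_{L,n}(q)$ be its colored $\mathfrak{g}$-Jones polynomial, multiplied by a signed power of $q$ so that it is a power series with positive constant term. The \emph{tail} of $L$, if it exists, is the series $\Phi^{\mathfrak{g}}_L(q)$ congruent to $\hat{J}^{\mathfrak{g}}_{L,n}(q)$ modulo $q^{n+1}$ for every $n\geq1$.
\end{dfn}

Much of the interest in tails comes from their relation to modular forms. For $(2,m)$-torus links and many small knots, the $\fsl_2$-tail is a product of theta and false theta functions~\cite{AD11,GL15,KO16,BO17}; see~\cite{Yua18} for $\fsl_3$. False theta functions are basic examples of quantum modular forms~\cite{Zag10,BN19}. However, no such product formula is known already for the knot $8_5$. Garoufalidis and Zagier~\cite{GZ23} discovered a more general kind of modularity, starting from a series that occurs in the tail of the tetrahedral spin network. Their series form a vector $F$, and $F(\gamma\tau)$ is related to $F(\tau)$ by a matrix that continues across a real half-line, although $F$ does not.

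Put $\ee(x)=\exp(2\pi ix)$, $q=\ee(\tau)$ and $\tq=\ee(-1/\tau)$, and let $\bH$ be the upper half-plane. For an open interval $I\subset\bR$, let $\cM_I$ be the field of meromorphic functions on $\bC_I=(\bC\setminus\bR)\cup I$. We write $\bC'=\bC_{(0,\infty)}$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\bZ)$ with $c\neq0$, let $I_\gamma=\{x\in\bR\mid cx+d>0\}$.

\begin{dfn}\label{dfn:qmf}
A \emph{quantum modular form} is a column vector $F$ of $N$ holomorphic $1$-periodic functions on $\bH$ such that
\begin{enumerate}
\item the components of $F$ are linearly independent over $\cM_I$ for every $I$, and
\item for every $\gamma$ with $c\neq0$ there is $\Omega_\gamma\in\mathrm{GL}_N(\cM_{I_\gamma})$ with $F(\gamma\tau)=\Omega_\gamma(\tau)F(\tau)$ on $\bH$.
\end{enumerate}
A $q$-series is \emph{quantum modular} if it is zero or a component of a quantum modular form.
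\end{dfn}

By (1), the matrices $\Omega_\gamma$ are unique, and $\Omega_{\gamma\gamma'}(\tau)=\Omega_\gamma(\gamma'\tau)\Omega_{\gamma'}(\tau)$ whenever both sides are defined on a common interval. Weight factors are absorbed in $\Omega_\gamma$.

Transformation laws of this type have been proved for individual examples, mainly by factorizing state integrals~\cite{BDP14,GK17}. They include the series of some hyperbolic knots~\cite{GZ23}, and Wheeler's results on Nahm sums of rank one~\cite{Whe23} and on a closed hyperbolic manifold~\cite{Whe25}. Garoufalidis and Wheeler~\cite{GW22} treated several families of $q$-difference equations. They conjectured that the $q$-holonomic module of every proper $q$-hypergeometric multisum is modular. The aim of this paper is to prove quantum modularity for the tails above and for all convergent multisums.

\begin{introthm}[Quantum modularity of tails, see Theorem~\ref{thm:tail}]\label{intro:tail}
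The $\fsl_2$-tail of every adequate link, in particular of every alternating link, is quantum modular. So is the one-row colored $\fsl_3$-tail of every anti-parallel $B$-adequate link.
\end{introthm}

\begin{introthm}[see Theorem~\ref{thm:multisum}]\label{intro:multisum}
Every convergent $q$-hypergeometric multisum is quantum modular.
\end{introthm}

Multisums are defined in Definition~\ref{dfn:term}. After sorting the terms by the fractional part of the exponent of $q$, they include all Nahm sums $\sum_n q^{n\cdot An/2+B\cdot n}/\prod_i(q;q)_{n_i}$ with rational $B$ and rational positive definite $A$. They also include partial theta series of any rank.

Both theorems rest on a single identity. Let $A$ be a symmetric integer $r\times r$ matrix with diagonal $\alpha=(A_{11},\dots,A_{rr})$. Assume that $A$ is \emph{copositive}, that is, $x\cdot Ax\geq0$ whenever all $x_i\geq0$. Its \emph{Nahm function} is
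\begin{equation}\label{eq:nahm}
f_A(y;q)=\sum_{n\in\bN^r}(-1)^{\alpha\cdot n}q^{(n\cdot An-\alpha\cdot n)/2}\frac{y_1^{n_1}\cdots y_r^{n_r}}{(q;q)_{n_1}\cdots(q;q)_{n_r}}.
\end{equation}

\begin{introthm}[see Theorem~\ref{thm:transform}]\label{intro:transform}
There are a finite set $K\subset\bZ^r$ and meromorphic functions $\Omega_k(z;\tau)$ on $\bC^r\times\bC'$ such that
\[
f_A(\ee(z);q)=\sum_{k\in K}\Omega_k(z;\tau)\,f_A(\tq^{\,k}\ee(z/\tau);\tq)\qquad(\tau\in\bH).
\]
\end{introthm}

The functions $\Omega_k$ are explicit linear combinations of shifts of one state integral. We never compute a factorization of this integral, and we assume nothing about its critical points. This matters for tails, whose quadratic forms are in general indefinite and may vanish on rays of the summation cone.

Let us state the limits of these results. As in~\cite{GW22}, the cocycle is allowed to have poles. This cannot be avoided in Theorem~\ref{intro:multisum}, since $\sum_{n\geq0}q^n$ transforms by the factor $(1-q)/(1-\tq)$. The conjecture of Garoufalidis and Wheeler concerns a full fundamental matrix of solutions. We prove its vector-valued form for the solution defined by a convergent sum, and we do not claim the matrix-valued form.

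The paper is organized as follows. Section~\ref{sect:pre} gives criteria for quantum modularity and the recurrences of Nahm functions. In Section~\ref{sect:integral}, we continue the state integral meromorphically and attach a formal expansion to it. We prove Theorem~\ref{intro:transform} in Section~\ref{sect:transform}, and Theorems~\ref{intro:tail} and~\ref{intro:multisum} in Section~\ref{sect:tail}. Appendix~\ref{app} collects formulas for the quantum dilogarithm and for clasped webs.

\section{Quantum modular forms and Nahm functions}\label{sect:pre}
We write $\bN=\{0,1,2,\dots\}$ and $(q)_n=(q;q)_n=\prod_{j=1}^n(1-q^j)$. The standard basis of $\bZ^r$ is $e_1,\dots,e_r$, and $\one=(1,\dots,1)$. The dot product is bilinear, and $y^n=\prod_i y_i^{n_i}$. The expressions $\ee(z)$ and $q^ky$ are taken coordinatewise for vectors.

Let $\cM=\cM_{(0,\infty)}$. Let $\cO$ be the ring of $1$-periodic holomorphic functions on $\bH$, and let $\cP$ be the field of $1$-periodic meromorphic functions on $\bC$. Let $\cH$ be the $\cP$-span of $\cO$. Every element of $\cP$ is a quotient of periodic entire functions, so every element of $\cH$ is a $\cP$-multiple of an element of $\cO$.

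\begin{dfn}
A finite-dimensional $\cP$-subspace $V\subset\cH$ is \emph{$S$-closed} if every $h\in V$ is a finite sum $h(\tau)=\sum_j\lambda_j(\tau)h_j(-1/\tau)$ with $\lambda_j\in\cM$ and $h_j\in V$. We denote the union of all $S$-closed spaces by $\cQ$.
\end{dfn}

Sums and products of $S$-closed spaces are $S$-closed, so $\cQ$ is a $\cP$-algebra. It contains $(q)_\infty^{\pm1}$ by the transformation law of the Dedekind eta function.

\begin{lem}\label{lem:indep}
If $h_1,\dots,h_d\in\cH$ are linearly independent over $\cP$, then they are linearly independent over $\cM_I$ for every half-line $I$.
\end{lem}
\begin{proof}
Let $I=(x,\infty)$; the other case is symmetric. Take a nontrivial relation $\sum\lambda_jh_j=0$ over $\cM_I$ with the fewest terms, and normalize one coefficient to be $1$. The functions $\lambda_j(\tau+1)\in\cM_I$ give another relation, and the difference of the two has fewer terms. Hence $\lambda_j(\tau+1)=\lambda_j(\tau)$. Then $\lambda_j$ extends to an element of $\cP$, a contradiction.
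\end{proof}

\begin{prop}\label{prop:criterion}
Every function in $\cQ\cap\cO$ is quantum modular.
\end{prop}
\begin{proof}
Let $h\neq0$ lie in $\cO$ and in an $S$-closed space $V$. Choose a basis $F$ of $V$ that consists of elements of $\cO$ and contains $h$. If $\lambda\in\cP$, then $\lambda(-1/\tau)\in\cM$. Therefore $F(\tau)=\Omega(\tau)F(-1/\tau)$ for a matrix $\Omega$ over $\cM$. It is invertible by Lemma~\ref{lem:indep}. This gives $\Omega_S=\Omega^{-1}$ for $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

For $c>0$ we construct $\Omega_\gamma$ by induction on $c$, following the continued fraction argument of~\cite{GW22}. Put $n=\lceil d/c\rceil$ and $\tau'=-1/(\tau+n)$. Then $\gamma\tau=\gamma'\tau'$, where $\gamma'$ has bottom row $(c',d')=(cn-d,c)$ and $0\leq c'<c$. For $\tau\in I_\gamma$ we have $\tau+n>0$ and $c'\tau'+d'=(c\tau+d)/(\tau+n)>0$. So we can take $\Omega_\gamma(\tau)=\Omega_{\gamma'}(\tau')\Omega_S(\tau+n)$, where $\Omega_{\gamma'}=1$ if $c'=0$. For $c<0$, the map $\gamma$ sends $I_\gamma$ onto $I_{\gamma^{-1}}$, and we take $\Omega_\gamma(\tau)=\Omega_{\gamma^{-1}}(\gamma\tau)^{-1}$.

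Finally, suppose that $\lambda F=0$ for a row vector $\lambda$ over $\cM_I$. Choose $\gamma$ with $\gamma(\infty)\in I$. It maps some half-line $J\subset I_\gamma$ into $I$. Then $\lambda(\gamma\tau)\Omega_\gamma(\tau)F(\tau)=0$ is a relation over $\cM_J$, so $\lambda=0$.
\end{proof}

The next lemma allows us to specialize a transformation law at a point where its coefficients have poles. For a Laurent series $h(\varepsilon,\tau)\in\cH((\varepsilon))$, put $(h|S)(\varepsilon,\tau)=h(\varepsilon/\tau,-1/\tau)$.

\begin{lem}\label{lem:lattice}
Let $F_1,\dots,F_N\in\cH((\varepsilon))$. Suppose that each $F_i$ is an $\cM((\varepsilon))$-linear combination of $F_1|S,\dots,F_N|S$. Then all coefficients of all $F_i$ belong to $\cQ$.
\end{lem}
\begin{proof}
Let $E$ be the $\cP((\varepsilon))$-span of the $F_i$, and let $E_0=E\cap\cH[[\varepsilon]]$. Elements of $E_0$ with $\cP$-independent constant terms are independent over $\cP((\varepsilon))$. So there is a maximal such family $v_1,\dots,v_d$, with $d\leq N$. Given $v\in E_0$, we can subtract a $\cP$-combination of the $v_j$ and divide by $\varepsilon$ without leaving $E_0$. Repeating this shows that the $v_j$ span $E_0$ over $\cP[[\varepsilon]]$.

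The hypothesis now gives $v_i=\sum_j\Omega_{ij}\cdot(v_j|S)$ with $\Omega_{ij}\in\cM((\varepsilon))$. The constant terms of the $v_j|S$ are independent over $\cM$, by Lemma~\ref{lem:indep} for $I=(-\infty,0)$. Hence no $\Omega_{ij}$ has a pole in $\varepsilon$. It follows that, for every $J$, the coefficients of $\varepsilon^0,\dots,\varepsilon^J$ in $v_1,\dots,v_d$ span an $S$-closed space. Each coefficient of $F_i$ lies in one of these spaces.
\end{proof}

From now on we fix a copositive matrix $A$ as in \eqref{eq:nahm}. Let $\bA$ be the ring of operators $\sum_{k\in\bZ^r}a_kT^k$, where the sum is finite, $a_k\in\bZ[q^{\pm1},y^{\pm1}]$, and $(T^kh)(y)=h(q^ky)$. We set
\[
X_i=T^{e_i},\qquad Y_i=(-1)^{\alpha_i}y_iT^{Ae_i},\qquad D_i=1-X_i-Y_i .
\]
Since $A$ is symmetric, $X_i$ and $Y_i$ commute with $X_j$ and $Y_j$ for $i\neq j$. Comparing coefficients in \eqref{eq:nahm} gives
\begin{equation}\label{eq:rec}
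D_if_A=0\qquad(i=1,\dots,r).
\end{equation}
We write $\equiv$ for congruence modulo the left ideal $\sum_i\bA D_i$. A \emph{denominator} is a finite product, possibly empty, of binomials $1\pm q^jy^\nu$ with $j\in\bZ$ and $0\neq\nu\in\bZ^r$.

The following lemma is a $q$-analogue of the functional equations used to continue Mellin transforms~\cite{NP13}.

\begin{lem}\label{lem:relation}
For every nonzero $\xi\in\bR^r$ there is a relation $p\equiv\sum_{\xi\cdot k>0}a_kT^k$ in which $p$ is a denominator.
\end{lem}
\begin{proof}
Give $a_kT^k$ the weight $\xi\cdot k$. The three terms of $D_i$ have weights $0$, $\xi_i$ and $(A\xi)_i$. Suppose that for some $i$ the smallest of these occurs only once. Multiplying $D_i$ on the left by the inverse of that term gives a relation with $p=1$.

Otherwise, each index $i$ is of one of the four types
\[
\xi_i=(A\xi)_i=0,\qquad \xi_i>(A\xi)_i=0,\qquad (A\xi)_i>\xi_i=0,\qquad \xi_i=(A\xi)_i<0 .
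\]
These conditions are rational, so some nonzero $\nu\in\bZ^r$ has the same types as $\xi$. Put $U_i=Y_i^{\nu_i}X_i^{-(A\nu)_i}$. In the first type $U_i=1$. In the other three, $U_i$ is a power of $q$ times a positive power of $Y_i$, $X_i^{-1}$ or $Y_i^{-1}X_i$, respectively. We have
\[
Y_i\equiv1-X_i,\qquad X_i^{-1}\equiv1+X_i^{-1}Y_i,\qquad Y_i^{-1}X_i\equiv-1+Y_i^{-1}.
\]
In the corresponding type, the left side has weight $0$ and the last term has positive weight. By induction on the exponent, $U_i$ is congruent to a signed power of $q$ plus terms of positive weight.

This congruence holds in the subring generated by $q^{\pm1},X_i^{\pm1},Y_i^{\pm1}$, modulo left multiples of $D_i$. These subrings commute with each other, so we may multiply the congruences. The total shift of $\prod_iU_i$ is $A\nu-A\nu=0$, and thus $\prod_iU_i=\pm q^jy^\nu$ for some $j$. This gives a relation in which $p$ is a binomial.
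\end{proof}

By compactness of the unit sphere, we can fix finitely many of these relations and constants $C_0\geq\eta>0$ with the following property. For each unit vector $\xi$, one of the relations involves only shifts $k$ with $\xi\cdot k\geq\eta$ and $|k|\leq C_0$. We call them the \emph{basic relations}. Put $R_0=C_0^2/\eta$. If $|x|\geq R_0$, then the basic relation for $\xi=x/|x|$ involves only shifts with
\begin{equation}\label{eq:step}
|x-k|\leq|x|-\eta/2,
\end{equation}
because $|x-k|^2\leq|x|^2-2\eta|x|+C_0^2\leq|x|^2-\eta|x|$.

\begin{lem}\label{lem:reduce}
For every $x\in\bR^r$ there is a relation $p\equiv\sum_{|k-x|\leq R_0}a_kT^k$ in which $p$ is a denominator. The function $f_A$ extends meromorphically to $(\bC^\times)^r\times\{0<|q|<1\}$, and it is locally a holomorphic function divided by a denominator.
\end{lem}
\begin{proof}
If $|x-l|>R_0$, multiply the basic relation for $x-l$ on the left by $T^l$. By \eqref{eq:step}, this expresses a denominator times $T^l$ through shifts that are closer to $x$ by at least $\eta/2$. Starting from $l=0$, we obtain the first claim in finitely many steps.

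By copositivity, \eqref{eq:nahm} converges when $|y_i|<|q|^{\alpha_i/2}$ for all $i$. Apply the first claim with $x=(L+R_0)\one$. It continues $pf_A$ holomorphically to $0<|y_i|<|q|^{\alpha_i/2-L}$, and $L$ is arbitrary.
\end{proof}

\section{The state integral of a Nahm function}\label{sect:integral}
For $\tau\in\bC'$, let $\bb=\sqrt{\tau}$ with $\Re\bb>0$, and let $\cc=\bb+\bb^{-1}$. We use a variable $u\in\bC^r$ and put
\[
y=\ee(\bb u),\qquad \ty=\ee(u/\bb).
\]
The operator $T^k$ acts by $u\mapsto u+\bb k$, which fixes $\ty$. The shift $u\mapsto u+k/\bb$ fixes $y$ and replaces $\ty$ by $\tq^{-k}\ty$. We denote by $\tilde{D}_i$ the operator obtained from $D_i$ by replacing $\bb$ with $\bb^{-1}$.

Let $\psi(\sigma)$ be Faddeev's quantum dilogarithm, normalized as in Appendix~\ref{app} so that its poles are $\bb\bN+\bb^{-1}\bN$. Put
\[
g(\sigma)=\ee\Big(\frac{\sigma\cdot A\sigma-\cc\,\alpha\cdot\sigma}{2}\Big),\qquad
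G(\sigma)=g(\sigma)\prod_{i=1}^r\psi(\sigma_i),\qquad
\kappa=\frac{-1}{2\pi i\operatorname{Res}_{\sigma=0}\psi}.
\]

\begin{dfn}
The \emph{state integral} of $A$ is
\[
Z(u;\bb)=\kappa^r\int_{-\frac{\cc}{4}\one+i\bR^r}G(\sigma)\,\ee(\sigma\cdot u)\,d\sigma .
\]
\end{dfn}

Put $u_0=\cc\,(A\one/4+\alpha/2+\one/8)$ and $\rho=\Re\cc/8$. For $R>0$, let $\cT_R$ be the tube $\{u\mid|\Re(u-u_0)|<R\}$. The integral converges on $\cT_\rho$. This tube is in general too narrow to contain the shifts that we need, so we have to continue $Z$.

\begin{prop}\label{prop:continue}
The function $Z$ extends meromorphically to $\bC^r\times\{\Re\bb>0\}$. It is locally a holomorphic function divided by a denominator $p(q,y)$. It satisfies $D_iZ=\tilde{D}_iZ=0$ for all $i$.
\end{prop}

We prove this after two lemmas. Note that $\Re\bb/\rho=8|\tau|/(1+|\tau|)$. Thus the steps $\bb k$ are short compared with the width of $\cT_\rho$ when $|\tau|$ is small.

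\begin{lem}\label{lem:converge}
The integral $Z$ is holomorphic in $(u,\bb)$ for $u\in\cT_\rho$, and it is invariant under $\bb\mapsto\bb^{-1}$. For fixed $\bb$ it is $O(\exp(C|\Im u|))$ on every smaller tube. If $|\tau|$ is small, then $D_iZ=0$ on $\cT_{\rho/2}$.
\end{lem}
\begin{proof}
Write $\sigma=-\frac{\cc}{4}\one+ix$. Up to a factor that is independent of $x$ and is $O(\exp(C|u|))$, the modulus of $g(\sigma)\ee(\sigma\cdot u)$ is
\[
\exp\big(-2\pi x\cdot(\Re(u-u_0)+\rho\one)\big).
\]
By Lemma~\ref{lem:psi}(3), we have $|\psi(\sigma_i)|\leq C\exp(4\pi\rho\min(x_i,0))$. So, up to the same factor, the integrand is bounded by
\[
C\exp\Big(-2\pi\rho\sum_i|x_i|-2\pi x\cdot\Re(u-u_0)\Big),
\]
locally uniformly in $\bb$. This proves holomorphy and the bound. The symmetry is clear from the definition.

The operator $1-X_i$ multiplies the integrand by $1-\ee(\bb\sigma_i)$, which turns $\psi(\sigma_i)$ into $\psi(\sigma_i-\bb)$. Substitute $\sigma+\bb e_i$ for $\sigma$ and use
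\[
g(\sigma+\bb e_i)=(-1)^{\alpha_i}g(\sigma)\,\ee(\sigma\cdot\bb Ae_i).
\]
We obtain the integral for $Y_iZ$, taken over a contour translated by $-\bb e_i$. There are no poles between the two contours. On the intermediate contours, the exponent in the bound above changes by $O(|x|\Re\bb)$. So the contour can be moved back when $u\in\cT_{\rho/2}$ and $|\tau|$ is small.
\end{proof}

\begin{lem}\label{lem:small}
There is $\tau_0>0$ such that the following hold for $|\tau|<\tau_0$.
\begin{enumerate}
\item The function $Z(\,\cdot\,;\bb)$ extends meromorphically to $\bC^r$, and $D_iZ=0$.
\item For every $\xi\in\bR^r$ there is a relation $p\equiv\sum_ka_kT^k$, with $p$ a denominator, such that $\xi+\bb k\in\cT_{\rho/2}$ for all $k$ that occur. In particular, $pZ$ is holomorphic and $O(\exp(C|\Im u|))$ for $\Re u$ near $\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
Each basic relation follows from finitely many shifts of the equations $D_iZ=0$. Hence, for small $|\tau|$, all basic relations hold for $Z$ on $\cT_{\rho/4}$, and $R_0\Re\bb<\rho/4$.

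Suppose that $Z$ is meromorphic on $\cT_R$, where $R\geq\rho$. A basic relation defines the meromorphic function $p^{-1}\sum_ka_kZ(u+\bb k)$ on the convex set $\bigcap_k(\cT_R-\bb k)$. This set contains $\cT_{\rho/4}$, where the function equals $Z$. Intersections of these convex sets with each other and with $\cT_R$ are connected and contain $\cT_{\rho/4}$, so the functions glue. Apply \eqref{eq:step} to $x=\Re(u_0-u)/\Re\bb$. It shows that these sets and $\cT_R$ cover $\cT_{R+\eta\Re\bb/2}$. Iterating proves (1).

For (2), apply Lemma~\ref{lem:reduce} with $x=(\Re u_0-\xi)/\Re\bb$ and use Lemma~\ref{lem:converge}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:continue}]
We use the argument of Hartogs' lemma. Let $\Delta$ be a closed disc in $\{\Re\bb>0\}$ whose interior contains a closed disc $\Delta_0$ on which $|\tau|<\tau_0$. Fix a large $R$. The formula $pZ=\sum_ka_kZ(u+\bb k)$ of Lemma~\ref{lem:small}(2) remains valid, with all arguments in $\cT_\rho$, when $\bb$ varies slightly. By compactness there is one denominator $p$ such that $pZ$ is holomorphic near the set
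\[
\{\,|u_i-u_{0,i}|\leq R\text{ for all }i,\ \bb\in\Delta_0\,\}.
\]
By Lemma~\ref{lem:converge}, $pZ$ is also holomorphic near the analogous set with $\bb\in\Delta$ and a radius $\rho_0>0$ independent of $R$.

Write $pZ=\sum_{m\in\bN^r}Z_m(\bb)(u-u_0)^m$ and $|m|=\sum m_i$. Cauchy's estimates give $|Z_m|\leq CR^{-|m|}$ on $\Delta_0$ and $|Z_m|\leq C\rho_0^{-|m|}$ on $\Delta$. Let $h(\bb)$ be the harmonic measure of $\partial\Delta_0$ in $\Delta\setminus\Delta_0$, extended by $1$ on $\Delta_0$. It is positive in the interior of $\Delta$. The two-constants theorem gives
\[
|Z_m(\bb)|\leq C\big(R^{h(\bb)}\rho_0^{1-h(\bb)}\big)^{-|m|}.
\]
Hence $pZ$ is holomorphic for $|u_i-u_{0,i}|<R^{h(\bb)}\rho_0^{1-h(\bb)}$. As $R$ and $\Delta$ grow, these regions contain any given compact subset of $\bC^r\times\{\Re\bb>0\}$. The equations $D_iZ=0$ persist by analytic continuation. The symmetry $\bb\mapsto\bb^{-1}$ then gives $\tilde{D}_iZ=0$.
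\end{proof}

Next, let $\tau\in\bH$. The poles of $G$ in all $r$ variables are the points $\lambda=\bb n+\bb^{-1}m$ with $n,m\in\bN^r$. At such a point $\ee(\lambda\cdot u)=y^n\ty^m$, and
\[
g(\lambda)=(-1)^{\alpha\cdot n}q^{(n\cdot An-\alpha\cdot n)/2}\cdot(-1)^{\alpha\cdot m}\tq^{-(m\cdot Am-\alpha\cdot m)/2}.
\]
By \eqref{eq:residue}, the formal sum of the residues obtained by moving all contours to the right is
\begin{equation}\label{eq:formal}
\hat{Z}(u)=f_A(y;q)\,f_A(\ty;\tq^{-1})\in\bC[[y,\ty]].
\end{equation}
It satisfies $D_i\hat{Z}=0$. This series usually diverges. It need not even be an asymptotic expansion of $Z$, which also has oscillating terms. Nevertheless, it satisfies all linear relations that $Z$ does, in the following sense. By a \emph{convergent Laurent series} we mean a monomial in $y,\ty$ times a power series that converges near the origin.

\begin{prop}\label{prop:formal}
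Let $\tau\in\bH$, let $h_0,\dots,h_N$ be convergent Laurent series, and let $v_1,\dots,v_N\in\cT_\rho$. Suppose that
\[
h_0(u)=\sum_{j=1}^Nh_j(u)Z(u+v_j)
\]
for $u=it$ whenever all coordinates of $t\in\bR^r$ are large. Then $h_0(u)=\sum_jh_j(u)\hat{Z}(u+v_j)$ as formal series in $y,\ty$.
\end{prop}
\begin{proof}
We remove the oscillating terms by averaging against a Gaussian. Choose $\omega\in\bR^r$ with positive entries that are linearly independent over $\bQ$, and let $\theta=\min_i\omega_i/2$. The monomials in $y,\ty$ are the functions $\ee(\lambda\cdot u)$ with $\lambda\in\bb\bZ^r+\bb^{-1}\bZ^r$. The numbers $\lambda\cdot\omega$ are distinct because $\tau\notin\bR$. For a function $h$ and large $s>0$, put
\[
\langle h\rangle(s)=\int_{|x|\leq\theta s}h(is\omega+ix)\exp(-\pi|x|^2)\,dx .
\]
We say that a formal Laurent series $\sum h_\lambda\ee(\lambda\cdot u)$ \emph{represents} $h$ if $\langle h\rangle$ has the asymptotic expansion
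\[
\langle h\rangle(s)\sim\sum_\lambda h_\lambda\exp(\pi\lambda\cdot\lambda-2\pi s\lambda\cdot\omega)\qquad(s\to\infty).
\]
Only finitely many $\lambda$ have $\Re\lambda\cdot\omega$ below a given bound, and the exponents are distinct. So at most one series represents $h$.

If $h$ has exponential growth on $i\bR^r$, then extending the integral to $\bR^r$ changes it by $O(\exp(-Ls))$ for every $L$. Hence a monomial represents itself. On the domain of integration we have $\Im u_i\geq s\omega_i/2$. There, removing enough terms from a convergent Laurent series leaves a remainder that is $O(\exp(-Ls))$, with $L$ as large as we like. So a convergent Laurent series also represents itself.

Now let $h=\ee(\mu\cdot u)Z(u+v)$, where $\ee(\mu\cdot u)$ is a monomial and $v\in\cT_\rho$. By Lemma~\ref{lem:converge} we may extend the integral to $\bR^r$ and apply Fubini's theorem. The result is
\[
\kappa^r\int G(\sigma)\,\ee(\sigma\cdot v)\exp\big(\pi(\sigma+\mu)\cdot(\sigma+\mu)-2\pi s(\sigma+\mu)\cdot\omega\big)\,d\sigma .
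\]
On vertical strips, $G$ grows at most exponentially away from its poles, while the last factor has Gaussian decay. So we can move each contour to a line $\Re\sigma_i=L$ free of poles. The terms in which some variable is still integrated are $O(\exp(-2\pi s(2\theta L+\Re\mu\cdot\omega)))$. The remaining terms are residues in all variables. By \eqref{eq:formal}, the series $\ee(\mu\cdot u)\hat{Z}(u+v)$ represents $h$.

Truncating $h_j$ and using the exponential bound on $Z$, we see that $h_j(u)\hat{Z}(u+v_j)$ represents $h_j(u)Z(u+v_j)$. The claim follows from uniqueness.
\end{proof}

\section{The modular transformation of Nahm functions}\label{sect:transform}
We define a finite bilinear pairing between solutions of the equations $\tilde{D}_i$ and solutions of the transposed equations. Consider the commuting operators on functions $w\colon\bZ^r\to\bC$ given by
\[
(\mathbf{D}_iw)(k)=w(k)-w(k+e_i)-(-1)^{\alpha_i}\ty_i\tq^{-k_i}w(k+Ae_i).
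\]
Let $\chi_j$ be multiplication by the indicator function of $\{k_j\leq0\}$, and put
\[
B=\sum_{\pi\in\mathfrak{S}_r}\operatorname{sgn}(\pi)\,[\mathbf{D}_{\pi(1)},\chi_1]\cdots[\mathbf{D}_{\pi(r)},\chi_r].
\]
Expressions of this form are familiar from cyclic cohomology~\cite{Con85}. Each commutator moves points by a bounded distance, and the $j$-th one is supported near the hyperplane $k_j=0$. Hence the matrix of $B$ has only finitely many nonzero entries $B_{k,l}$. They lie in $\bZ[\tq^{\pm1},\ty]$.

\begin{thm}\label{thm:transform}
For $\tau\in\bH$, we have the identity of meromorphic functions
\begin{equation}\label{eq:main}
f_A(y;q)=\sum_{k,l\in\bZ^r}B_{k,l}(\ty;\tq)\,Z(u+l/\bb;\bb)\,f_A(\tq^{\,\alpha-k}\ty;\tq).
\end{equation}
\end{thm}

Theorem~\ref{intro:transform} follows on setting $z=\bb u$ and using Proposition~\ref{prop:continue}. We denote the right side of \eqref{eq:main} by $W(u)$ and first show that it depends only on $y$.

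\begin{lem}\label{lem:periodic}
We have $W(u+e_j/\bb)=W(u)$ for all $j$.
\end{lem}
\begin{proof}
Fix a generic $u$, and put $w(k)=Z(u+k/\bb)$ and $v(k)=f_A(\tq^{\,\alpha-k}\ty;\tq)$. Then $W(u)=\langle v,Bw\rangle$, where $\langle v,w\rangle=\sum_kv(k)w(k)$. Proposition~\ref{prop:continue} gives $\mathbf{D}_iw=0$. The transposed operator is
\[
(\mathbf{D}_i^{\mathsf{t}}v)(k)=v(k)-v(k-e_i)-(-1)^{\alpha_i}\ty_i\tq^{\,\alpha_i-k_i}v(k-Ae_i),
\]
so \eqref{eq:rec} gives $\mathbf{D}_i^{\mathsf{t}}v=0$.

Replacing $u$ by $u+e_j/\bb$ translates $v$, $w$ and all the $\mathbf{D}_i$ by $e_j$. This has the same effect as replacing $\chi_j$ by $\chi_j+h$, where $h$ is the indicator function of $\{k_j=1\}$.

Let $\vartheta_1,\dots,\vartheta_r$ be generators of an exterior algebra, and let $d=\sum_i\vartheta_i\mathbf{D}_i$. Then $d^2=0$, so each $[d,\chi_i]$ anticommutes with $d$. Moreover, $[d,\chi_1]\cdots[d,\chi_r]=\vartheta_1\cdots\vartheta_rB$. Put
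\[
C=[d,\chi_1]\cdots[d,\chi_{j-1}]\,h\,[d,\chi_{j+1}]\cdots[d,\chi_r].
\]
The change in $\vartheta_1\cdots\vartheta_rB$ is
\[
[d,\chi_1]\cdots[d,h]\cdots[d,\chi_r]=(-1)^{j-1}\big(dC-(-1)^{r-1}Cd\big).
\]
Like $B$, the operator $C$ has finitely many nonzero entries. Therefore $\langle v,dCw\rangle=\langle d^{\mathsf{t}}v,Cw\rangle=0$ and $\langle v,Cdw\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transform}]
Both sides are meromorphic on $\bC^r\times\bH$. So we may fix $\tau\in\bH$ with $|\tau|<\tau_0$ and assume that all $y_i$ are small.

Modulo $\bb^{-1}\bZ^r$, every $u$ has a representative with $\Re u$ in the cube $[0,\Re\bb^{-1}]^r$. For such $u$, the moduli $|y_i|$ and $|\ty_i|$ are comparable to $\exp(-2\pi\Re\bb\,\Im u_i)$ and $\exp(-2\pi\Re\bb^{-1}\Im u_i)$. Thus, when the $y_i$ are small, the finitely many functions $f_A(\tq^{\,\alpha-k}\ty;\tq)$ in $W$ are given by convergent power series.

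By Lemma~\ref{lem:small}(2) and compactness, there is a denominator $p(y)$ such that every $p(y)Z(u+l/\bb)$ that occurs is holomorphic and $O(\exp(C|\Im u|))$ for $\Re u$ near the cube. By Lemma~\ref{lem:periodic}, $pW$ is a holomorphic function of $y$ on a product of punctured discs. It is bounded by a power of $|y_1\cdots y_r|^{-1}$. Hence $pW$ is a convergent Laurent series in $y$ alone.

Now take $u\in i\bR^r$. After enlarging $p$, Lemma~\ref{lem:small}(2) with $\xi=\Re(l/\bb)$ gives identities
\[
p(y)Z(u+l/\bb)=\sum_ma_{l,m}(y)\,Z(u+l/\bb+\bb m),\qquad l/\bb+\bb m\in\cT_\rho ,
\]
with Laurent polynomials $a_{l,m}$. They are consequences of the equations $D_iZ=0$, so they hold for $\hat{Z}$ too. Substitute them into $pW$, apply Proposition~\ref{prop:formal}, and then undo the substitution for $\hat{Z}$. We obtain the identity of formal series
\begin{equation}\label{eq:compare}
pW=p\,f_A(y;q)\sum_{k,l}B_{k,l}(\ty;\tq)\,f_A(\tq^{-l}\ty;\tq^{-1})\,f_A(\tq^{\,\alpha-k}\ty;\tq).
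\end{equation}

The last sum is a power series in $\ty$. At $\ty=0$ we have $[\mathbf{D}_i,\chi_j]=0$ for $i\neq j$, and $([\mathbf{D}_j,\chi_j]w)(k)=\delta_{k_j,0}\,w(k+e_j)$. So the only nonzero entry of $B$ at $\ty=0$ is $B_{0,\one}=1$, and the sum has constant term $1$. The left side of \eqref{eq:compare} does not involve $\ty$. Comparing the terms of degree zero in $\ty$ gives $W=f_A(y;q)$.
\end{proof}

\begin{eg}
For $A=(2)$ we have the Rogers--Ramanujan function $f_A(y;q)=\sum_nq^{n^2-n}y^n/(q)_n$. After using $\tilde{D}_1Z=0$, formula \eqref{eq:main} becomes
\[
f_A(y;q)=Z(u)\,f_A(\tq^{\,2}\ty;\tq)+\tq\,\ty\,Z(u+1/\bb)\,f_A(\tq^{\,3}\ty;\tq).
\]
\end{eg}

\begin{rmk}
In the second case of the proof of Lemma~\ref{lem:relation}, we have $\xi\cdot A\xi\leq|\xi|^2$. This case cannot occur if $A-I$ is positive definite. Then all denominators can be taken to be $1$, and the functions $\Omega_k$ of Theorem~\ref{intro:transform} are holomorphic on $\bC^r\times\bC'$.
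\end{rmk}

We now specialize $y$ to a power of $q$. Let $\beta\in\bZ^r$. A binomial $1\pm q^j\ee(\nu\cdot z)$ is a unit near $\{z=0\}\times\bH$, except that $1-\ee(\nu\cdot z)$ is a unit times $\nu\cdot z$. So the proof of Lemma~\ref{lem:reduce} gives a product $\Lambda(z)$ of nonzero linear forms such that $\Lambda(z)f_A(q^\beta\ee(z);q)$ is holomorphic near $\{0\}\times\bH$.

\begin{prop}\label{prop:taylor}
All Taylor coefficients of $\Lambda(z)f_A(q^\beta\ee(z);q)$ at $z=0$ belong to $\cQ\cap\cO$.
\end{prop}
\begin{proof}
They clearly belong to $\cO$. Enlarge the set $K$ of Theorem~\ref{intro:transform} so that it contains $\beta$. Choose $\omega\in\bR^r$ with entries linearly independent over $\bQ$, and put
\[
F_k(\varepsilon,\tau)=f_A(q^k\ee(\varepsilon\omega);q)\in\cO((\varepsilon)),\qquad k\in K .
\]
For $l\in K$, substitute $z=\varepsilon\omega+\tau l$ in Theorem~\ref{intro:transform}. No denominator vanishes identically under this substitution, since $\nu\cdot\omega\neq0$ for $\nu\neq0$. We have $\ee(z/\tau)=\ee(\varepsilon\omega/\tau)$, and thus
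\[
F_l=\sum_{k\in K}\Omega_k(\varepsilon\omega+\tau l;\tau)\cdot(F_k|S).
\]
The factors $\Omega_k(\varepsilon\omega+\tau l;\tau)$ are meromorphic on $\bC\times\bC'$, so they expand in $\cM((\varepsilon))$. By Lemma~\ref{lem:lattice}, the coefficients of $\Lambda(\varepsilon\omega)F_\beta$ lie in $\cQ$.

These coefficients are the values at $\omega$ of the homogeneous parts of the Taylor series. The admissible $\omega$ are dense in $\bR^r$. So each Taylor coefficient is a complex linear combination of finitely many such values.
\end{proof}

\section{Quantum modularity of tails}\label{sect:tail}
We first reduce general multisums to Nahm functions.

\begin{dfn}\label{dfn:term}
Let $P\subset\bR^s$ be a rational polyhedron, and let $\chi\colon\bZ^s\to\bC$ be periodic under a sublattice of finite index. Put $\Sigma=\{n\in P\cap\bZ^s\mid\chi(n)\neq0\}$. A \emph{$q$-hypergeometric term} is a function on $\Sigma$ of the form
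\[
\varphi(n)=\chi(n)\,q^{Q(n)}\prod_j(q)_{L_j(n)}^{\pm1}.
\]
Here $Q$ is a rational polynomial of degree at most $2$ with integer values on $\Sigma$. The finitely many $L_j$ are affine functions with integer coefficients and nonnegative values on $\Sigma$. The multisum $\sum_{n\in\Sigma}\varphi(n)$ is \emph{convergent} if $Q(n)\to+\infty$ as $|n|\to\infty$ in $\Sigma$.
\end{dfn}

The level sets of $\chi$ in $\Sigma$ are defined by linear inequalities and congruences. Every such set is a finite disjoint union of sets $v+\bN g_1+\dots+\bN g_m$, with linearly independent integer vectors $g_i$; see~\cite{ES69}. We subdivide further, replacing each $g_i$ by $2g_i$, and call the resulting sets \emph{pieces}. On a piece, $\chi$ is constant and $Q$ is a polynomial with integer coefficients in the coordinates $k\in\bN^m$.

\begin{prop}\label{prop:generating}
Suppose that $Q$ is bounded below on $\Sigma$. Let $\ell$ be an integer linear form with $\ell(n)\geq c|n|-C$ on $\Sigma$, where $c>0$. Then
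\[
H(t)=\sum_{n\in\Sigma}\varphi(n)\,t^{\ell(n)}
\]
converges for $0<|t|<1$. The function $H(\ee(\varepsilon))$ continues meromorphically to $\varepsilon=0$, and its Laurent coefficients there belong to $\cQ\cap\cO$.
\end{prop}
\begin{proof}
We may assume that $\Sigma$ is a piece, with coordinates $k\in\bN^m$. The quadratic part of $Q$ is $k\cdot A_0k/2$, where $A_0$ is an integer matrix with even diagonal. It is copositive because $Q$ is bounded below. The functions $L_j$ have nonnegative coefficients in $k$.

Multiply and divide $\varphi$ by $\prod_i(q)_{k_i}$. Keep the new factors $1/(q)_{k_i}$, and expand every other Pochhammer symbol by Euler's formulas
\[
(q)_L=(q)_\infty\sum_{j\geq0}\frac{q^{j(L+1)}}{(q)_j},\qquad
\frac{1}{(q)_L}=\frac{1}{(q)_\infty}\sum_{j\geq0}\frac{(-1)^jq^{j(j-1)/2+j(L+1)}}{(q)_j}.
\]
Each expansion adds a row and a column with nonnegative entries to the matrix, and it produces the sign required in \eqref{eq:nahm}. Thus
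\[
H(t)=\chi\,q^{n_1}t^{n_2}(q)_\infty^{n_3}\,f_A(q^\beta t^\omega;q)
\]
for a copositive matrix $A$, integers $n_1,n_2,n_3$ and integer vectors $\beta,\omega$. Each new variable $j$ contributes at least $j$ to the exponent of $q$. So for $0<|t|<1$ the series $f_A$ converges absolutely in a neighborhood of $y=q^\beta t^\omega$.

The line $z=\varepsilon\omega$ may lie in the zero set of the polynomial $\Lambda$ of Proposition~\ref{prop:taylor}. Choose $\omega'$ with $\Lambda(\omega')\neq0$. By homogeneity,
\[
\Lambda(\varepsilon\omega+\delta\omega')=c'\varepsilon^{a}\delta^{b}+O(\delta^{b+1})
\]
for some $c'\neq0$ and $a,b\in\bN$. For small $\varepsilon\in\bH$, the function $f_A(q^\beta\ee(z);q)$ is holomorphic near $z=\varepsilon\omega$. Hence $c'\varepsilon^af_A(q^\beta\ee(\varepsilon\omega);q)$ is the coefficient of $\delta^b$ in $\Lambda(z)f_A(q^\beta\ee(z);q)$ at $z=\varepsilon\omega+\delta\omega'$. The claim follows from Proposition~\ref{prop:taylor}, because $\cQ\cap\cO$ is a ring containing $q^{\pm1}$ and $(q)_\infty^{\pm1}$.
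\end{proof}

\begin{thm}\label{thm:multisum}
Every convergent $q$-hypergeometric multisum belongs to $\cQ\cap\cO$. In particular, it is quantum modular.
\end{thm}
\begin{proof}
We may assume that $\Sigma$ is a piece, identified with $\bN^m$. Write $Q=Q_2+Q_1+Q_0$ as a sum of homogeneous parts. We first show that $Q$ grows at least linearly.

The form $Q_2$ is nonnegative on $\bR_{\geq0}^m$. A zero of $Q_2$ in this orthant is a minimum, so the partial derivatives in the directions of its support vanish. Hence the zero set is the union of the rational cones
\[
\{k\in\bR^m_{\geq0}\mid k_i=0\text{ for }i\notin I,\ \ \partial_iQ_2(k)=0\text{ for }i\in I\},\qquad I\subset\{1,\dots,m\}.
\]
By convergence, $Q_1$ is positive on the integer generators of these cones, and so on all nonzero points of the zero set. On the simplex $\sum k_i=1$, we therefore have $Q_1\geq c$ near the zero set and $Q_2\geq c$ elsewhere, for some $c>0$. This gives $Q(k)\geq c\sum k_i-C$.

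Thus the multisum converges absolutely for $|q|<1$. Apply Proposition~\ref{prop:generating} with $\ell(k)=\sum k_i$. The multisum is the limit of $H(t)$ as $t\to1^-$, which is the constant Laurent coefficient of $H(\ee(\varepsilon))$. Proposition~\ref{prop:criterion} gives the last claim.
\end{proof}

We do not have a convergent multisum for a general $\fsl_3$-tail. Instead, we use Yuasa's degree estimates to write the tail as a limit of finite sums with no terms of negative degree.

\begin{lem}\label{lem:sl3}
Let $L$ be an anti-parallel $B$-adequate link. There is a $q$-hypergeometric term $\varphi(n,x)$ with $n\geq0$, $|x|\leq C(n+1)$ and $Q\geq0$ on its support, such that the sums $w_n=\sum_x\varphi(n,x)$ satisfy
\[
w_n-\Phi^{\fsl_3}_L\in q^{n+1}\bZ[[q]]\qquad(n\geq1).
\]
\end{lem}
\begin{proof}
Take a diagram of $L$ as in~\cite[Definition~4.1]{Yua20}. Replacing each twist region by two parallel arcs gives disjoint circles; let $c$ be their number. Adequacy means that the two arcs in each region lie on different circles. Let $W_n$ be the closed $\fsl_3$-web obtained by replacing each circle with $n$ parallel clasped copies and inserting the clasp of type $(n,n)$ in each twist region. We use the following three facts from~\cite{Yua20}.
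\begin{enumerate}
\item The minimum degree of $W_n$ is $-cn$, and $\pm q^{cn}W_n$ agrees with $\Phi^{\fsl_3}_L$ in degrees less than $n+1$. The sign is the one that makes the constant term positive (Propositions~3.9 and~4.8, and Theorem~4.16).
\item Expanding the clasps of type $(n,n)$ gives
\[
W_n=\sum_{0\leq t_i\leq n}\ \prod_i(-1)^{t_i}q^{t_i(t_i+1)/2}\qb{n}{t_i}^2\qb{2n+1}{t_i}^{-1}W_n(t),
\]
where $\qb{n}{t}=(q)_n/((q)_t(q)_{n-t})$. The web $W_n(t)$ consists of one-row clasps and strands, with $t_i$ strands turning back on each side of the $i$-th region (Definition~2.5).
\item The minimum degree of $W_n(t)$ is at least $-c(n,t)$, where $c(n,t)$ is the number of circles left when its clasps are erased (Proposition~3.9).
\end{enumerate}
We have $c(n,0)=cn$. Increasing one $t_i$ by $1$ is a saddle move, which changes the number of circles by one. By adequacy, the first such move joins two circles. Hence $c(n,t)\leq cn+\sum t_i-2$ for $t\neq0$.

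Expand $W_n(t)$ by Lemma~\ref{lem:web}. Every term in that expansion has leading coefficient $+1$, so its degree is at least the minimum degree of $W_n(t)$. Together with (2), this writes $q^{cn}W_n$ as a finite sum of terms $(-1)^{\sum t_i}q^{Q}\prod_j(q)_{L_j}^{\pm1}$. The summation variables $x$ consist of $t$ and the labels of Lemma~\ref{lem:web}. The pairs $(n,x)$ range over the lattice points of a rational polyhedron on which $|x|\leq C(n+1)$.

By (3), we have $Q\geq0$ for $t=0$. For $t\neq0$ we have $Q\geq\sum_it_i(t_i-1)/2+2>0$. In particular, the sign in (1) is $+$. Finally, discard all terms with $Q\notin\bZ$. This imposes a periodic condition, and it preserves the congruence because $\Phi^{\fsl_3}_L\in\bZ[[q]]$.
\end{proof}

\begin{thm}\label{thm:tail}
Let $\Phi$ be the $\fsl_2$-tail of an adequate link, or the one-row colored $\fsl_3$-tail of an anti-parallel $B$-adequate link. Then $\Phi$ is quantum modular.
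\end{thm}
\begin{proof}
By Proposition~\ref{prop:criterion}, it is enough to show that $\Phi\in\cQ\cap\cO$.

Garoufalidis and L\^e~\cite{GL15} proved that the $\fsl_2$-tail of an alternating link is a regular generalized Nahm sum. This means that it is a power of $(q)_\infty$ times a sum of terms $\pm q^{Q(n)}/\prod_j(q)_{L_j(n)}$ over the lattice points of a rational cone, with $Q(n)\to+\infty$. So Theorem~\ref{thm:multisum} applies. By Armond and Dasbach~\cite{AD17}, the tail of an adequate link is a product of tails of alternating links. Normalizations by powers of $1-q$ do not matter, since $\cQ\cap\cO$ is a ring containing $(1-q)^{\pm1}$.

For $\fsl_3$, take $w_n$ as in Lemma~\ref{lem:sl3}. Each $w_n$ is holomorphic in the unit disc. On a circle $|q|=q_0<1$ the Pochhammer symbols and their inverses are uniformly bounded, so $|w_n|$ grows at most polynomially in $n$. The difference $w_{n+1}-w_n$ vanishes to order at least $n+1$ at $q=0$. By the Schwarz lemma, $w_n$ converges to $\Phi$ locally uniformly in the disc. Therefore
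\[
\Phi=\lim_{t\to1^-}(1-t)H(t),\qquad H(t)=\sum_{n\geq0}w_nt^n .
\]
Proposition~\ref{prop:generating} applies to $H$ with $\ell=n$. Thus $\Phi$ is the constant Laurent coefficient of $(1-\ee(\varepsilon))H(\ee(\varepsilon))$, and it belongs to $\cQ\cap\cO$.
\end{proof}

\appendix
\section{Formulas for the quantum dilogarithm and clasped webs}\label{app}
Let $\Phi_{\bb}$ be Faddeev's quantum dilogarithm~\cite{Fad95}, in the notation of~\cite[Appendix~A]{AK14}. We put $\psi(\sigma)=\Phi_{\bb}(i\sigma+i\cc/2)$. For $\tau\in\bH$ this reads
\[
\psi(\sigma)=\frac{(q\,\ee(\bb\sigma);q)_\infty}{(\ee(\sigma/\bb);\tq)_\infty}.
\]
The standard properties of $\Phi_{\bb}$ take the following form.

\begin{lem}[{\cite{Fad95,AK14}}]\label{lem:psi}
\leavevmode
\begin{enumerate}
\item The function $\psi$ is meromorphic on $\bC\times\{\Re\bb>0\}$ and invariant under $\bb\mapsto\bb^{-1}$. Its poles are $\bb\bN+\bb^{-1}\bN$. The pole at $0$ is simple, and all poles are simple if $\tau\notin\bR$.
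\item $\psi(\sigma-\bb^{\pm1})=(1-\ee(\bb^{\pm1}\sigma))\,\psi(\sigma)$.
\item On a vertical strip, $\psi(\sigma)\to1$ as $\Im\sigma\to+\infty$, and $\psi(\sigma)\,\ee((\sigma+\cc/2)^2/2)$ tends to a constant as $\Im\sigma\to-\infty$. The convergence is locally uniform in $\bb$.
\end{enumerate}
\end{lem}

By (1), the constant $\kappa$ of Section~\ref{sect:integral} is holomorphic for $\Re\bb>0$. Iterating (2) gives, for $\tau\in\bH$ and $n,m\in\bN$,
\begin{equation}\label{eq:residue}
-2\pi i\kappa\operatorname*{Res}_{\sigma=\bb n+m/\bb}\psi(\sigma)=\frac{1}{(q;q)_n\,(\tq^{-1};\tq^{-1})_m}.
\end{equation}

For $a\in\bN^3$, we write $[a]=(q)_{a_1+a_2+a_3}/((q)_{a_1}(q)_{a_2}(q)_{a_3})$.

\begin{lem}\label{lem:web}
Let $W$ be a closed planar $\fsl_3$-web without trivalent vertices, consisting of one-row clasps joined by bundles of parallel strands. Then
\[
W=\sum_aq^{Q(a)}\prod_{\text{\rm bundles }e}[a_e]\prod_{\text{\rm clasps }v}[a_v]^{-1}.
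\]
Here each bundle $e$ has a label $a_e\in\bN^3$ whose entries add up to its number of strands. The incoming labels and the outgoing labels at a clasp $v$ have the same sum $a_v$. The rational polynomial $Q$ has degree at most $2$, and it does not depend on the numbers of strands.
\end{lem}
\begin{proof}
A one-row clasp is a linear combination of braids, so we can evaluate $W$ in the standard vertex model~\cite{Tur88}. Draw all clasps upright, and give every strand a letter in $\{1,2,3\}$. Cups and caps contribute powers of $q$ whose exponents are linear in the numbers of each letter.

Up to a scalar, a positive crossing acts on the basis $e_i\otimes e_j$ by the symmetric matrix
\[
e_i\otimes e_j\longmapsto
\begin{cases}
e_j\otimes e_i&(i<j),\\
q^{1/2}e_i\otimes e_i&(i=j),\\
e_j\otimes e_i+(q^{1/2}-q^{-1/2})e_i\otimes e_j&(i>j).
\end{cases}
\]
The clasp is the orthogonal projection onto the common $q^{1/2}$-eigenspace of these crossings. This space is spanned by the vectors $\sum_wq^{\operatorname{inv}(w)/2}e_w$. In each of them, $w$ runs over the words with a given content $a$, and $\operatorname{inv}(w)$ counts inversions. We have $\sum_wq^{\operatorname{inv}(w)}=[a]$. So the entry of the clasp between words $w,w'$ of content $a$ is
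\[
q^{(\operatorname{inv}(w)+\operatorname{inv}(w'))/2}/[a],
\]
and the entry is zero if the contents differ.

Fix the content $a_e$ of every bundle. Inversions between different bundles at the same side of a clasp contribute a quadratic expression in the contents. Inversions within a bundle are counted once at each of its two ends. Summing over the words on the bundle $e$ therefore gives $[a_e]$.
\end{proof}

\end{document}
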